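# Power of Score Oracles in Parallel Sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be a distribution on $\{\pm1\}^n$. A diffusion sampler accesses $\mu$ through the scores of its Gaussian smoothings, and $\widetilde O(\sqrt n)$ rounds of polynomially many score queries are known to suffice. The published lower bounds all exploit errors in the oracle. We ask whether exact scores, or more generally exact weighted counts, allow sampling in polylogarithmically many rounds.

They do not. We prove that $\widetilde\Omega(n^{1/3})$ rounds are necessary, even if the algorithm may evaluate the generating polynomial of $\mu$ exactly at polynomially many arbitrary points in each round. This rules out a black-box reduction of polylogarithmic depth from sampling to weighted counting.

We also consider scores with inverse-polynomial error. Here we raise the lower bound of Kou and Wang from $\widetilde\Omega(n^{1/3})$ to $\widetilde\Omega(\sqrt n)$ rounds, which matches the known upper bound up to logarithmic factors.

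## 1 Introduction

Reducing sampling to counting is a basic technique in randomized algorithms [JVV86], and it underlies both autoregressive and diffusion models. The standard reductions are sequential. Whether they can be parallelized has been studied for combinatorial distributions [MVV87, AHSS21, AHL+23] and for arbitrary distributions given by an oracle [AGR24, ABC+25, KW26].

Let $\mu$ be an unknown distribution on $\{\pm1\}^n$. In the *parallel sampling problem*, a randomized algorithm submits a batch of queries in each round, chosen from the answers of earlier rounds, and finally outputs a sample. Computation between rounds is free. We want to minimize the number of rounds, subject to a polynomial total number of queries.

The answer may depend on the oracle. If the oracle reports probabilities of subcubes, then $\widetilde\Omega(n^{1/3})$ rounds are necessary [AGR24]. *Weighted* counting is much stronger. It finds a point of the support in one round by isolation [MVV87], and it gives samplers of polylogarithmic depth for determinantal point processes and Eulerian tours [AHL+23]. Diffusion models try to learn an oracle of this kind.

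### 1.1 Models and our results

A *product function* has the form $\varphi(x)=\prod_i\varphi_i(x_i)$ with arbitrary $\varphi_i:\{\pm1\}\to\mathbb R$. Given such a function, the *weighted counting oracle* returns the real number $\mathbb E_\mu\varphi$.

For $\tau>0$, let $\mu_\tau=\mu*N(0,\tau^2I)$. Given $y\in\mathbb R^n$ and $\tau$, the *exact score oracle* returns
$$\nabla\ln\mu_\tau(y)=\frac{M_\mu(y/\tau^2)-y}{\tau^2},\qquad\text{where}\quad M_\mu(\theta)=\frac{\mathbb E_\mu[x\,e^{\langle\theta,x\rangle}]}{\mathbb E_\mu[e^{\langle\theta,x\rangle}]}.\tag{1}$$
One score query can be simulated by $n+1$ simultaneous weighted counting queries. An *$\varepsilon$-accurate score oracle* is a fixed function within Euclidean distance $\varepsilon/\tau^2$ of (1) at every $(y,\tau)$.

We say that an algorithm *fails on $\mu$* if its output is at total variation distance $1-o(1)$ from both $\mu$ and the smooth target $\mu_{1/4}$. We study two questions.

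**Q1.** Do exact scores, or exact weighted counts, allow every distribution to be sampled in polylogarithmically many rounds?

**Q2.** How many rounds are needed when the scores have inverse-polynomial error?

Our first theorem gives a negative answer to **Q1**. In both theorems, $c>0$ is an absolute constant and $n\le Q\le 2^{n^{1/4}}$.

**Theorem 1.** *Every randomized algorithm that makes at most $Q$ weighted counting or exact score queries in at most*
$$c\,n^{1/3}/(\log Q\cdot\log n)^{2/3}$$
*rounds fails on some distribution $\mu$ on $\{\pm1\}^n$.*

The theorem places no restriction on the signs, magnitudes or precision of the weights. Our second theorem, together with the $\widetilde O(\sqrt n)$-round sampler of [ABC+25], answers **Q2** up to logarithmic factors.

**Theorem 2.** *For every randomized algorithm that makes at most $Q$ score queries in at most*
$$c\,\sqrt n/\log^{3/2}Q$$
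*rounds, there are a distribution $\mu$ on $\{\pm1\}^n$ and a $(1/Q)$-accurate score oracle for $\mu$ on which the algorithm fails.*

### 1.2 Comparison with prior work

Anari et al. [ABC+25] gave an $\widetilde O(\sqrt n)$-round sampler for Gaussian smoothings of distributions with polynomially bounded support. Xun and Price [XP26] proved that $\widetilde\Omega(\sqrt n)$ approximate score queries are necessary in total, and they raised the case of exact scores as an open direction. A bound on total queries does not exclude a sampler with a single large round.

Kou and Wang [KW26] proved the first polynomial round lower bounds, again for approximate scores. For smooth targets they obtain $\widetilde\Omega(n^{1/3})$ rounds and leave a polynomial gap to the upper bound. They also prove a linear bound for a different family of targets, outside the setting considered here. We know of no published superconstant round lower bound for polynomially many exact score or weighted counting queries.

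| Oracle | Resource | Bound | Reference |
|---|---|---|---|
| Scores | Rounds | $\widetilde O(\sqrt n)$ | [ABC+25] |
| Approximate scores | Total queries | $\widetilde\Omega(\sqrt n)$ | [XP26] |
| Approximate scores | Rounds | $\widetilde\Omega(n^{1/3})$ | [KW26] |
| Approximate scores | Rounds | $\widetilde\Omega(\sqrt n)$ | Theorem 2 |
| Exact scores, weighted counting | Rounds | $\widetilde\Omega(n^{1/3})$ | Theorem 1 |

*Table 1. All round bounds allow polynomially many queries.*

### 1.3 Connections to related areas

**Conditional sampling on hypergraphs.** Parts of our constructions resemble the hyperedge estimator of Chanda, Das, Ghosh and Mishra [CDGM26]. It halves the vertex set at random until few hyperedges remain, and it detects this moment by collisions among random certificates. It judges each deletion of vertices by the fraction of certificates that survive it.

Similar notions appear in our lower bounds. Both of our instances superpose subsamples taken at successive halving rates. In the second proof, survival and collision probabilities of random certificates measure what the algorithm has learned. We do not need the theorems of [CDGM26].

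**Parallel search.** Hidden blocks that can be discovered only one at a time were introduced by Karp, Upfal and Wigderson [KUW88] and applied to sampling in [AGR24]. The version with random codebooks of increasing rates, which is the skeleton of Section 3, is due to Kou and Wang [KW26]. Our contribution there is the protection against exact, signed queries.

**Sketching and privacy.** Subsampling at geometric rates is classical [VV86, IW05]. Our masking measure behaves like Indyk's heavy-tailed sketch for $\ell_1$ [Ind06]. Lemma 10 is a stability argument in the style of differential privacy [DMNS06].

### 1.4 Notations

Logarithms are to base two, and $n$ is sufficiently large. For a signed measure $m$, write $m(\varphi)=\sum_xm(x)\varphi(x)$. The symbol $\mathcal U$ denotes the uniform distribution on the relevant coordinates. Algorithms are Borel measurable and are defined on all real answer sequences.

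After increasing $Q$ polynomially, we may assume that it is a power of two. In Section 3 we may also assume that all queries are weighted counting queries. Other parameters are local to their sections.

### 1.5 Organization of the paper

Section 2 outlines both proofs. Sections 3 and 4 prove Theorems 1 and 2. Section 5 gives consequences, and Section 6 states what remains open. The appendix records two standard tools.

## 2 Technical Overview

### 2.1 Exact Oracles

**Why the existing constructions fail.** Suppose that $\mu$ is a product of random codes on hidden blocks. An approximate oracle can suppress the tiny influence of the later blocks. An exact oracle reports this influence, and linear combinations of answers can cancel the larger terms that hide it. The distribution itself must therefore contain noise that affects every function in the span of the queries.

**Masking by a halving ensemble.** Subsample the cube at each of the rates $1,\frac12,\frac14,\dots$, and weight the surviving points inversely to the rate. For every function in a fixed space of polynomial dimension, some surviving point carries an inverse-polynomial share of its $L_1$ norm. We multiply the weights by continuous random numbers. A small change in these numbers can then imitate the influence of the next block exactly.

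**Choosing the amplitudes.** Each stage needs its own ensemble, which the previous ensemble must mask in turn. Shrinking the whole ensemble at every stage would leave too little noise at late stages. We instead assign each point a *sharpness* relative to the queries, and let the amplitude of the noise depend on the subsampling rate. The noise is then weak only where the signal is weaker still.

### 2.2 Approximate Oracles

**Beyond hidden blocks.** With $L$ hidden blocks of size $b$, adjacent code rates must differ by about $\sqrt b$ bits. This forces $L\le n^{1/3}$. We use public blocks instead, and place a halving ensemble in each. Its points are the vertices of a sparse random $L$-partite graph, and a sample of $\mu$ is a noisy encoding of a clique.

**Measuring progress by random certificates.** A query induces a distribution on cliques, whose samples we call certificates. Deleting a vertex that few certificates contain barely changes the answer, so the algorithm does not know that vertex.

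Suppose that two independent certificates share many unknown vertices. Those vertices must have weights in a narrow range: much heavier ones are unlikely to exist, and much lighter ones rarely collide. The ensemble spreads its mass evenly over $\Theta(b)$ scales, so this is unlikely once $b\gg L\log Q$. Hence the known cliques grow by $O(\log Q)$ vertices per round, and we can take $L=\widetilde\Theta(\sqrt n)$.

## 3 Lower Bound for Exact Oracles

This section proves Theorem 1. Section 3.1 defines the instance and states the masking lemma. Sections 3.2 and 3.3 prove that lemma, and Section 3.4 handles adaptivity.

### 3.1 The hard distribution

Set
$$\lambda=16\log Q,\quad L=\Big\lfloor\tfrac1{40}\big(n/(\lambda\log n)^2\big)^{1/3}\Big\rfloor,\quad b=\lfloor n/L\rfloor,\quad r=\lceil3\sqrt b\log n\rceil,\quad \Delta=\lambda r.$$
These choices give
$$4L\Delta\le b/10,\qquad\text{and hence}\qquad r\ge 8L\lambda.\tag{2}$$

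Partition the first $Lb$ coordinates uniformly at random into blocks $A_1,\dots,A_L$ of size $b$. The remaining coordinates are independent uniform signs. They multiply each answer by a known number, so we ignore them. Put $F_t=A_{t+1}\cup\dots\cup A_L$. Given the partition, all the choices below are independent.

**Codes.** Let $c_t$ be the empirical distribution of $2^{4t\Delta}$ independent uniform points of $\{\pm1\}^{A_t}$. Write $c_{\le t}=c_1\otimes\dots\otimes c_t$.

**Ensembles.** For $0\le t<L$ and each level $k\in\{0,\dots,|F_t|\}$, retain each $x\in\{\pm1\}^{F_t}$ with probability $2^{k-|F_t|}$. A retained pair $a=(k,x)$ is an *atom*. It receives a uniform multiplier $g_a\in[0,1]$. Define
$$\zeta_t=\sum_{a=(k,x)}g_a\,\alpha_t(k)\,2^{-k}\delta_x,\qquad \alpha_t(k)=n^{-3}\min\Big\{1,\;2^{(k/(L-t)-(4t+6)\Delta)/r}\Big\}.$$
Given the partition, $\mathbb E\zeta_t=w_t\,\mathcal U$, where $w_t=\frac12\sum_k\alpha_t(k)\le n^{-2}$.

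With $\beta_t=\prod_{j<t}(1-w_j)$, let
$$m_t=\sum_{j<t}\beta_j\,c_{\le j}\otimes\zeta_j+\beta_t\,c_{\le t}\otimes\mathcal U\qquad(0\le t\le L).$$
The hard distribution is $\mu=m_L/m_L(1)$. We give the algorithm the unnormalized answers and assume that its first query is the constant function $1$. This only helps it.

**One stage.** Fix $1\le t<L$, and put $F=F_{t-1}$, $\ell=L-t+1$ and $K=(4t+2)\Delta$. Then $m_{t+1}-m_t=\beta_{t-1}c_{\le t-1}\otimes e$, where
$$e=(1-w_{t-1})\,c_t\otimes\big[(\zeta_t-w_t\mathcal U)+(1-w_t)(c_{t+1}-\mathcal U)\otimes\mathcal U\big].\tag{3}$$

Each atom $a=(k,x)$ of $\zeta_{t-1}$ defines a functional $a(\varphi)=\alpha_{t-1}(k)2^{-k}\varphi(x)$, so that $\zeta_{t-1}(\varphi)=\sum_ag_aa(\varphi)$. For a space $V$ of functions on $\{\pm1\}^F$, let $s(V)$ be the solution of
$$\sum_as_a\,a(\varphi)=e(\varphi)\qquad\text{for all }\varphi\in V\tag{4}$$
of least $\ell_1$ norm, with ties broken by the $\ell_2$ norm. A solution exists because level $|F|$ retains every point. Note that $s(V)$ does not depend on the vector $g$ of multipliers of $\zeta_{t-1}$.

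**Lemma 3 (Masking lemma).** *Fix $A_1,\dots,A_{t-1}$. Let $V$ be the span of at most $Q$ fixed product functions on $\{\pm1\}^F$, including the constant $1$. Then $g-s(V)$ lies outside the unit cube with probability at most $3/n$.*

### 3.2 Sharpness of a space of queries

Fix a factorization of each product function in Lemma 3. For $A\subseteq F$, let $V_A$ be the span of the partial products $\prod_{i\in A}\varphi_i$. Fixing the coordinates outside $A$ turns any member of $V$ into a member of $V_A$. Define
$$\kappa_A(x)=\max_{0\ne f\in V_A}\frac{|f(x_A)|}{\mathcal U(|f|)},\qquad \iota_A(x)=\log\max_{B\subseteq A}\frac{\kappa_B(x)}{n^{2|A\setminus B|}}.$$
Both depend only on $x_A$, and $\iota_A\ge\log\kappa_A\ge0$. The *sharpness* of $x$ is $d(x)=\mathbb E_A\,\iota_A(x)$, where $A$ is a uniform $b$-subset of $F$.

**Lemma 4.** *The following statements hold.*

1. *$\kappa_{A\cup B}\le\kappa_A\kappa_B$ for disjoint $A,B$.*
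2. *$\mathcal U(2^{\iota_A})\le2Q$ for every $A$.*
3. *$\mathbb E_A\,2^{\pm(\iota_A(x)-d(x))/r}\le2$ for every $x$ and either sign.*
4. *$\mathcal U(2^{\ell(d-r)})\le1$.*

*Proof.* (1) For $f\in V_{A\cup B}$, apply the definition of $\kappa$ first on $A$ and then on $B$:
$$|f(x_A,x_B)|\le\kappa_A(x)\,\mathbb E_z|f(z,x_B)|\le\kappa_A(x)\kappa_B(x)\,\mathcal U(|f|).$$

(2) Take an Auerbach basis $(f_i)$ of $V_B$ for the norm $\mathcal U(|\cdot|)$ (Lemma 16). Then $\kappa_B\le\sum_i|f_i|$, so $\mathcal U(\kappa_B)\le Q$. Summing over $B\subseteq A$ gives $\mathcal U(2^{\iota_A})\le Q(1+n^{-2})^n\le2Q$.

(3) Part 1 and the bound $\kappa_{\{i\}}\le2$ show that
$$\iota_A-2\log n\le\iota_{A\cup\{i\}}\le\iota_A+1.$$
Exchanging one element of $A$ thus changes $\iota_A(x)$ by at most $3\log n$. Apply Lemma 17 with $u=\pm(\ln2)/r$.

(4) By Jensen's inequality, $2^{\ell d(x)}\le\mathbb E\prod_{j\ge t}2^{\iota_{A_j}(x)}$, where the expectation is over the partition of $F$. For uniform $x$ the factors are independent. Hence $\mathcal U(2^{\ell d})\le(2Q)^\ell\le2^{\ell r}$. ∎

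We equip $V$ with the norm
$$\|\varphi\|=\mathcal U(|\varphi|\rho),\qquad\text{where}\quad\rho(x)=\min\{1,2^{(d(x)-K)/r}\}.$$
This norm does not depend on the partition of $F$. Since $d\ge0$ and $K/r\le(4L-2)\lambda$, inequality (2) gives
$$2^{-\Delta/2}\,\mathcal U(|\varphi|)\le2^{-\lambda}\|\varphi\|\qquad\text{and}\qquad\max_x|\varphi(x)|\le4^n\|\varphi\|.\tag{5}$$

### 3.3 Proof of the masking lemma

We show that the signal $e$ is small in this norm and that the atoms are large. Say that $x$ *survives* if $\iota_{A_t}(x)<K-\Delta$. Let $\mathcal E$ be the event that every point in the support of $c_t$ survives.

**Lemma 5 (The signal is small).** *We have $\Pr[\mathcal E]\ge1-1/n$. Moreover, for every $\varphi\in V$,*
$$\mathbb E\big[\mathbf 1_{\mathcal E}|e(\varphi)|\big]\le5(n+2)2^{-\lambda}\|\varphi\|.$$

**Lemma 6 (Some atom is large).** *With probability at least $1-1/n$, every $\varphi\in V$ satisfies $\max_a|a(\varphi)|\ge\|\varphi\|/(4Qn^5)$, where $a$ ranges over the atoms of $\zeta_{t-1}$.*

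*Proof of Lemma 5.* By Lemma 4(2) and Markov's inequality, $\mathcal E$ fails with probability at most $2^{4t\Delta}\cdot2Q\cdot2^{-(4t+1)\Delta}\le1/n$.

By (3), $e$ is a sum of at most $n+2$ terms of the form $\alpha\,c_t\otimes(\nu-\mathbb E\nu)\otimes\mathcal U$. Here $0\le\alpha\le1$, the measure $\nu$ lives on a set $D$ of coordinates, and its mean is taken given the partition. There are two kinds of terms:

- the code $\nu=c_{t+1}$, for which $D=A_{t+1}$ and we put $k=K+2\Delta$;
- a level $\nu=2^{-k}\sum_{a=(k,x)}g_a\delta_x$ of $\zeta_t$, for which $D=F_t$ and $\alpha\le\alpha_t(k)$.

In both cases, $\mathbb E\nu\le\mathcal U$ and $\operatorname{Var}\nu(\psi)\le2^{-k}\mathcal U(\psi^2)$ for every $\psi$.

Fix a term, and call $x$ *heavy* if $\kappa_D(x)>2^{k-\Delta}$. We split $\varphi$ according to whether $x$ is heavy.

**Points that are not heavy.** Condition on the partition and on $c_t$, and put $S=(c_t\otimes\mathcal U)(|\varphi|)$. Integrate this part of $\varphi$ over the coordinates outside $D$, against $c_t\otimes\mathcal U$, to obtain a function $\psi$ on $\{\pm1\}^D$. The definition of $\kappa_D$ gives $|\psi|\le2^{k-\Delta}S$, and clearly $\mathcal U(|\psi|)\le S$. Hence $\operatorname{Var}\nu(\psi)\le2^{-\Delta}S^2$. Since $\mathbb ES=\mathcal U(|\varphi|)$, the expected absolute contribution is at most $2^{-\lambda}\|\varphi\|$ by (5).

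**Heavy points.** On $\mathcal E$, only surviving points contribute. Averaging over $c_t$ and $\nu$ bounds the expected absolute contribution by
$$2\,\mathbb E_{x\sim\mathcal U}\big[|\varphi(x)|\cdot\alpha\Pr[x\text{ survives and is heavy}]\big],$$
where the probability is over the partition. We claim that
$$\alpha\Pr[x\text{ survives and is heavy}]\le2^{1-\lambda}\rho(x).\tag{6}$$
If $d(x)\ge K$, then $\rho(x)=1$, and Lemma 4(3) bounds the probability of survival by $2\cdot2^{-\Delta/r}=2^{1-\lambda}$.

Now let $d(x)<K$. For the code, heaviness implies $\iota_{A_{t+1}}(x)>K+\Delta$. By Lemma 4(3), this has probability at most $2\cdot2^{(d(x)-K-\Delta)/r}=2^{1-\lambda}\rho(x)$.

For level $k$, heaviness and Lemma 4(1) imply that the average of $\iota_{A_j}(x)$ over $j>t$ exceeds $k/(\ell-1)-\Delta$. By Jensen's inequality and Lemma 4(3), this has probability at most $2\cdot2^{(d(x)-k/(\ell-1)+\Delta)/r}$. Multiplying by $\alpha_t(k)\le2^{(k/(\ell-1)-K-4\Delta)/r}$ proves (6).

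Thus the heavy points contribute at most $4\cdot2^{-\lambda}\|\varphi\|$. Summing over the terms completes the proof. ∎

*Proof of Lemma 6.* Put $H=Qn^2$, and recall that $\alpha_{t-1}(k)=n^{-3}\min\{1,2^{(k/\ell-K)/r}\}$. Fix $\varphi$ with $\|\varphi\|=1$. We first show that some atom has $|a(\varphi)|\ge1/(2Hn^3)$, except with probability $e^{-H/4}$.

For $\varphi(x)\neq0$, let $k(x)=\lfloor\log(H|\varphi(x)|\rho(x))\rfloor$. If $k(x)>|F|$ for some $x$, then the atom $(|F|,x)$ works. It is always present, and $\alpha_{t-1}(|F|)=n^{-3}$ because $b\ge K$.

Otherwise, call $x$ *useful* if $k(x)\ge\max\{0,\ell(d(x)-r)\}$. For useful $x$ we have $\alpha_{t-1}(k(x))\ge\rho(x)/(2n^3)$, so the pair $(k(x),x)$ works if it is retained. Every other $x$ satisfies
$$H|\varphi(x)|\rho(x)\le2\big(1+2^{\ell(d(x)-r)}\big).$$
By Lemma 4(4), those points contribute at most $4/H\le1/2$ to $\|\varphi\|$. Therefore
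$$\sum_{x\text{ useful}}2^{k(x)-|F|}\ge H/4.$$
The pairs are retained independently, so all are missed with probability at most $e^{-H/4}$.

The unit sphere of $V$ has an $8^{-n}$-net of size at most $16^{nQ}$. The bound fails somewhere on this net with probability at most $16^{nQ}e^{-H/4}\le1/n$. By (5), every atom satisfies $|a(\psi)|\le n^{-3}4^n\|\psi\|$ on $V$. Passing from the net to the sphere therefore loses at most $n^{-3}2^{-n}\le1/(4Hn^3)$. ∎

*Proof of Lemma 3.* Let $(\varphi_i)$ be an Auerbach basis of $(V,\|\cdot\|)$, and put $X=\sum_i|e(\varphi_i)|$. On the event of Lemma 6, every $\varphi\in V$ satisfies
$$|e(\varphi)|\le X\|\varphi\|\le4Qn^5X\max_a|a(\varphi)|.$$
By the Hahn–Banach theorem, (4) then has a solution of $\ell_1$ norm at most $4Qn^5X$.

The vector $g$ is uniform on the cube and independent of $s(V)$. Given $s(V)$, it follows that $g-s(V)$ leaves the cube with probability at most $\|s(V)\|_1$. By Lemmas 5 and 6, the total probability is at most
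$$\frac2n+4Qn^5\cdot Q\cdot5(n+2)\,2^{-\lambda}\le\frac3n.\qquad∎$$

### 3.4 From fixed queries to adaptive algorithms

For an adaptive algorithm, the shift $s(V)$ depends on $g$ through the answers. The next lemma shows that it still preserves volume.

**Lemma 7.** *Let $a_1,\dots,a_q,s\in\mathbb R^N$ and $e_1,\dots,e_q\in\mathbb R$ be Borel functions of $g\in\mathbb R^N$. Suppose that $(a_i,e_i)$ is a function of $(\langle a_j,g\rangle)_{j<i}$, that $s$ is a function of $(\langle a_j,g\rangle)_{j\le q}$, and that $\langle a_i,s\rangle=e_i$ for all $i$. Then $g\mapsto g-s$ preserves Lebesgue measure.*

*Proof.* We use induction on $q$. For $q=0$ the map is a translation. For $q\ge1$, both $a_1$ and $e_1$ are constant. If $a_1=0$, discard it. Otherwise rotate so that $a_1$ lies along the first axis. The first coordinate $s_1$ of $s$ is then constant.

For fixed $g_1$, the map on the other coordinates satisfies the hypothesis with $q-1$ vectors: delete the first coordinate $a_{i,1}$ of each $a_i$, and replace $e_i$ by $e_i-a_{i,1}s_1$. Fubini's theorem completes the induction. ∎

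*Proof of Theorem 1.* Fix the coins of an algorithm with $L-1$ rounds. Let $\Pr_t$ refer to its run on $m_t$, with all the random choices of Section 3.1 made in advance. Write $g^{(t)}$ for the multipliers of $\zeta_t$.

For $1\le t<L$, let $V_t$ be the span of the factors on $F_{t-1}$ of the queries in the first $t$ rounds. Let $\mathcal B_t$ be the event that $g^{(t-1)}-s(V_t)$ leaves the cube. The measure $m_{t-1}$ is determined by $A_1,\dots,A_{t-1}$, their codes, and $\zeta_0,\dots,\zeta_{t-2}$. Conditioning on these fixes $V_t$, so Lemma 3 gives
$$\Pr\nolimits_{t-1}[\mathcal B_t]\le3/n.\tag{7}$$

Next, let $\mathcal A$ be any event determined by the first $t$ rounds and by the random choices other than $g^{(t-1)}$. We claim that
$$\Pr\nolimits_{t+1}[\mathcal A]\le\Pr\nolimits_t[\mathcal A]+\Pr\nolimits_t[\mathcal B_t].\tag{8}$$
Fix those other choices, so that each answer is an affine function of $g=g^{(t-1)}$. Compute $V_t$ from the run on $m_t$. By (3) and (4), the run on $m_{t+1}$ with multipliers $g-s(V_t)$ receives the same answers for $t$ rounds. By Lemma 7, this change of multipliers preserves volume. It sends each point of the cube at which neither $\mathcal A$ nor $\mathcal B_t$ occurs on $m_t$ to a point of the cube at which $\mathcal A$ does not occur on $m_{t+1}$. This proves (8).

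The first-round queries are fixed, so $\Pr_1[\mathcal B_1]=\Pr_0[\mathcal B_1]$. For $t\ge2$, the event $\mathcal B_t$ is determined by the first $t-1$ rounds and by the choices other than $g^{(t-2)}$. Hence (7) and (8) give
$$\Pr\nolimits_t[\mathcal B_t]\le3/n+\Pr\nolimits_{t-1}[\mathcal B_{t-1}]\le3t/n.$$

Let $\mathcal X$ consist of the $y\in\mathbb R^n$ whose signs on $A_L$ are within Hamming distance $b/4$ of the support of $c_L$. Since $m_{L-1}$ does not involve $c_L$, Hoeffding's inequality and (2) give
$$\Pr\nolimits_{L-1}[\text{output}\in\mathcal X]\le2^{b/10}e^{-b/8}=o(1).$$
By (8), the probability under $\Pr_L$ is also $o(1)$.

On the other hand, $\beta_L=1-o(1)$, and the ensembles have expected total mass at most $L/n^2$. Gaussian noise of standard deviation $1/4$ flips each sign with probability below $10^{-4}$. So with probability $1-o(1)$, both $\mu$ and $\mu_{1/4}$ give $\mathcal X$ mass $1-o(1)$. Averaging over the coins of the algorithm yields an instance on which it fails. ∎

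## 4 Lower Bound for Approximate Oracles

This section proves Theorem 2. Section 4.1 defines the instance, Section 4.2 analyzes the vertices that the algorithm has not found, and Section 4.3 bounds the progress in one round.

### 4.1 The hard distribution

Set
$$\Gamma=Q^6,\quad h=16\log\Gamma,\quad p=2^{-h}=\Gamma^{-16},\quad L=\big\lfloor\sqrt{n/(340h)}\big\rfloor,\quad B=17hL,\quad b=20B.$$
Fix disjoint blocks $A_1,\dots,A_L$ of size $b$. A *candidate* is a triple $v=(j,k,\sigma)$ with $j\in[L]$, $k\in\{B+1,\dots,2B\}$ and $\sigma\in\{\pm1\}^{A_j}$.

Retain each candidate independently with probability $\pi_v=2^{k-b}$. Independently, join each pair of candidates from different blocks with probability $p$. Let $G$ be the graph induced on the retained candidates. For $\theta\in\mathbb R^n$, define
$$z_\theta(v)=\frac{2^{-k}}B\prod_{i\in A_j}\Big(1+\frac{\sigma_i\tanh\theta_i}2\Big),\qquad w_\theta(T)=p^{-\binom{|T|}2}\prod_{v\in T}z_\theta(v).$$

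A *certificate* for $\theta$ is a random clique $T$ of $G$, possibly empty, drawn with probability proportional to $w_\theta(T)$. We denote its law by $P_{G,\theta}$, or simply $P_\theta$. Deleting vertices from $G$ conditions the certificate to avoid them.

To sample $x$ from $\mu=\mu_G$, first draw $T\sim P_0$. Then draw the coordinates independently. If $(j,k,\sigma)\in T$ and $i\in A_j$, set $x_i=\sigma_i$ with probability $3/4$. All other coordinates are uniform. Reweighting this joint law by $e^{\langle\theta,x\rangle}$ changes the law of $T$ to $P_\theta$.

**The oracle.** Put $\eta=1/(2Q\sqrt n)$. Given $(y,\tau)$, round $y/\tau^2$ to a nearest point $\theta$ of the grid $(\eta/n)\mathbb Z^n$. In (1), replace $M_\mu(y/\tau^2)$ by $M_\mu(\theta)+\xi_\theta$, where the vectors $\xi_\theta$ are drawn once, independently and uniformly from $[-\eta,\eta]^n$.

The partial derivatives of $M_\mu$ are covariances of signs, so they lie in $[-1,1]$. The error is thus at most $2\eta$ per coordinate, and the oracle is $(1/Q)$-accurate. We may regard the algorithm as querying grid points $\theta$ and receiving $M_\mu(\theta)+\xi_\theta$.

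**Lemma 8 (Flatness).** *For every $\theta$, the sum of $\pi_vz_\theta(v)$ over the candidates of one block is $1$. The candidates with $z_\theta(v)\in[a,2^sa]$ contribute at most $(s+1)/B$ to this sum.*

*Proof.* The product $\pi_vz_\theta(v)$ does not depend on $k$, and its sum over $\sigma$ is $1/B$. For each $\sigma$, at most $s+1$ values of $k$ put $z_\theta(v)$ in the interval. ∎

Let $\mathcal X_G$ be the set of $y\in\mathbb R^n$ for which $G$ has a clique of at least $L/4$ vertices, each of whose patterns $\sigma$ agrees with the signs of $y$ in at least $0.74b$ places.

**Lemma 9.** *With probability $1-o(1)$, both $\mu$ and $\mu_{1/4}$ give $\mathcal X_G$ mass $1-o(1)$.*

*Proof.* Let $Z$ be the sum of $w_0(T)$ over the cliques of $G$. By Lemma 8, each set of blocks contributes $1$ in expectation, so $\mathbb EZ=2^L$. Group pairs of cliques by their intersection, and use $z_0(v)\le2^{-B}$. This gives
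$$\mathbb EZ^2\le4^L\big(1+2^{-B}p^{-L}\big)^L=(1+o(1))\,4^L.$$
Hence $Z\ge2^{L-1}$ with probability $1-o(1)$. Cliques with fewer than $L/4$ vertices have expected total weight $\sum_{j<L/4}\binom Lj=o(2^L)$, so they are negligible.

Given $T$, each sign in a block used by $T$ agrees with its pattern independently with probability at least $0.749$, even after smoothing. Hoeffding's inequality and a union bound over the blocks finish the proof. ∎

### 4.2 Light vertices

Fix a deterministic algorithm with $R<L/(4h)$ rounds. Let $\Theta_t$ be the set of grid points queried in the first $t$ rounds. Define $\Theta_{R+1}=\Theta_R\cup\{\theta^*\}$, where $\theta^*$ is three times the sign vector of the output. The transcript $\Pi_t$ of the first $t$ rounds determines $\Theta_{t+1}$, and $L|\Theta_{R+1}|\le\Gamma$.

A vertex $v$ is *$t$-light* if $P_\theta[v\in T]\le2/\Gamma$ for every $\theta\in\Theta_t$. The run is *regular* if every coordinate of every queried $\xi_\theta$ is at distance at least $\eta/(Qn^2)$ from $\pm\eta$. Each new grid point has fresh noise, so the run is regular with probability at least $1-1/n$.

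**Lemma 10 (Deletion lemma).** *Let $W$ be a set of at most $L$ candidates, and let $f\ge0$. Then*
$$\mathbb E\big[\mathbf 1\{\text{regular},\ W\subseteq G,\ \text{all of }W\text{ is }t\text{-light}\}\,f(G,\Pi_t)\big]\le2\prod_{v\in W}\pi_v\cdot\mathbb E\big[\mathbf 1\{W\cap G=\emptyset\}\,f(G+W,\Pi_t)\big].$$
*On the right, $\Pi_t$ is the transcript on $G$, so it is independent of the edges incident to $W$.*

*Proof.* Fix $G\supseteq W$ and a regular transcript for which $W$ is light. For each $\theta\in\Theta_t$, a certificate meets $W$ with probability at most $2L/\Gamma$. Deleting $W$ therefore changes each coordinate of $M_\mu(\theta)$ by at most $4L/\Gamma\le\eta/(Qn^2)$.

The likelihood of a transcript is the product of the uniform noise densities at the distinct queried points. It is thus the same under $G-W$ as under $G$. Finally, the two choices of retained candidates have probability ratio $\prod_{v\in W}\pi_v/(1-\pi_v)\le2\prod_{v\in W}\pi_v$. ∎

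We need two definitions for an induced subgraph $H$ of $G$, both relative to $\Theta_{t+1}$.

- A vertex $w$ is *visible* in $H$ if $P_{H,\theta}[w\in T]\ge\Gamma^{-6}$ for some $\theta\in\Theta_{t+1}$.
- If $\theta\in\Theta_{t+1}$ and $P_{H,\theta}[w\in T]\ge\Gamma^{-4}$, then the *shadow* of $(w,\theta)$ in $H$ is
$$I=\{w':P_{H,\theta}[w'\notin T\mid w\in T]\le1/(2L)\}.$$
The empty set also counts as a shadow.

A certificate has at most $L$ vertices, so there are at most $\Gamma^7$ visible vertices and at most $2\Gamma^5$ shadows. A shadow has at most one vertex in each block. Hence the shadow of $(w,\theta)$ satisfies
$$P_{H,\theta}[I\subseteq T\mid w\in T]\ge1/2.\tag{9}$$

**Lemma 11.** *With probability $1-o(1)$, the following hold for all $0\le t\le R$ and all $\theta\in\Theta_{t+1}$.*

*(a) For every $t$-light $v$, the $P_\theta$-probability that $T$ contains $v$ but misses some neighbour of $v$ that is visible in $G-v$ is less than $\Gamma^{-6}$.*

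*(b) If $v$ is $t$-light, $I$ is a shadow in $G-v$, and $v$ is adjacent to all of $J\subseteq I$, then $z_\theta(v)<p^{2|J|-|I|-1}$.*

*(c) For independent $T,T'\sim P_\theta$, the probability that $T\cap T'$ contains a $t$-light $v$ with $z_\theta(v)\le p^{|T\cap T'|}$ is less than $\Gamma^{-11}$.*

*(d) The $P_\theta$-probability that, for some integers $u\ge h$ and $m\in[L]$, the certificate contains $u$ vertices that are $t$-light and have $z_\theta(v)\in[p^m,p^{m-2u}]$ is less than $\Gamma^{-11}$.*

*Proof.* Fix $t$. In each part we sum over $\theta$ and over the light vertices involved, and we apply Lemma 10 on the event of a regular run. We then condition on the smaller graph and its transcript, and average over the edges at the added vertices. Adding vertices can only increase the normalizing constant of $P_\theta$, so we may divide by that of the smaller graph.

(a) Let $T_1$ be a clique of the smaller graph that avoids the block of $v$. Then $T_1+v$ is a clique with probability $p^{|T_1|}$, and its weight is $w_\theta(T_1)z_\theta(v)p^{-|T_1|}$. Independently, $v$ has a visible neighbour outside $T_1$ with probability at most $\Gamma^7p$. By Lemma 8, the expected sum of the probabilities in (a) is at most
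$$2\,\mathbb E\sum_\theta\sum_v\pi_vz_\theta(v)\,\Gamma^7p\le2\Gamma^8p.$$

(b) Fix $\theta$, $I$ and $J$. By Lemma 8, the candidates with $z_\theta(v)\ge p^{2|J|-|I|-1}$ have $\sum\pi_v\le Lp^{|I|+1-2|J|}$. Each is adjacent to all of $J$ with probability at most $p^{|J|}$. Since $\sum_{J\subseteq I}p^{|I\setminus J|}\le2$, the expected number of violations is at most $8\Gamma^6p$.

(c) Write $T=T_1+v$ and $T'=T_2+v$. The required edges at $v$ are present with probability $p^{|T_1\cup T_2|}$. So the expected product of the two weights is at most
$$w_\theta(T_1)w_\theta(T_2)\,z_\theta(v)^2p^{-|T_1\cap T_2|}\le w_\theta(T_1)w_\theta(T_2)\,z_\theta(v)\,p,$$
where we used $z_\theta(v)\le p^{|T_1\cap T_2|+1}$. The expected sum of the probabilities in (c) is therefore at most $2\Gamma p$.

(d) Fix $\theta$, $u$ and $m$, and add a set $W$ of $u$ candidates from distinct blocks with values in the interval. The expected probability that the certificate contains $W$ is at most $\prod_{v\in W}z_\theta(v)$. By Lemma 8,
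$$\sum_W\prod_{v\in W}\pi_vz_\theta(v)\le\binom Lu\Big(\frac{2uh+1}B\Big)^u\le\Big(\frac{3ehL}B\Big)^u\le2^{-u}.$$
Summing over $\theta$, $m$ and $u\ge h$ bounds the expected sum of the probabilities in (d) by $4\Gamma p$.

Since $p=\Gamma^{-16}$, Markov's inequality bounds the probability of a regular run with a violation at time $t$ by $O(\Gamma^{-2})$. A union bound over $t$ completes the proof. ∎

### 4.3 Progress in one round

Fix a run that satisfies Lemma 11. The rest of the argument is deterministic.

At most $\Gamma^2$ pairs $(v,\theta)$ with $\theta\in\Theta_{R+1}$ have marginal $P_\theta[v\in T]\ge1/\Gamma$. By the pigeonhole principle, there is $\gamma\in(1/\Gamma,2/\Gamma]$ such that no marginal at these $\theta$ lies in $(\gamma-\Gamma^{-4},\gamma)$. Define the set of *known* vertices by
$$\mathcal K_t=\{v:P_\theta[v\in T]\ge\gamma\text{ for some }\theta\in\Theta_t\}.$$
Every vertex outside $\mathcal K_t$ is $t$-light. The next lemma shows that a clique of known vertices is always witnessed by a single query.

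**Lemma 12.** *Let $t\le R$, and let $J\subseteq\mathcal K_t$ be a nonempty clique. There are $a\in J$ and $\theta\in\Theta_t$ with $P_\theta[a\in T]\ge\gamma$ and*
$$P_\theta[a\in T,\ w\notin T]\le\Gamma^{-6}\qquad\text{for every }w\in J.$$

*Proof.* Order the queries consistently with the rounds. For $w\in J$, let $\theta_w$ be the first query at which $w$ has marginal at least $\gamma$. Let $\theta$ be the latest of these queries. Among the $w$ with $\theta_w=\theta$, let $a$ have the smallest marginal at $\theta$. If $\theta$ was first asked in round $s+1$, then $a$ is $s$-light.

Take $w\in J\setminus\{a\}$. If $w$ is visible in $G-a$ relative to $\Theta_{s+1}$, then Lemma 11(a) gives the bound. Otherwise,
$$P_{\theta_w}[w\in T,\ a\notin T]<\Gamma^{-6}.$$
The marginal of $a$ at $\theta_w$ then exceeds $\gamma-\Gamma^{-6}$, so it is at least $\gamma$ by the choice of $\gamma$. This forces $\theta_w=\theta$. The choice of $a$ now gives
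$$P_\theta[a\in T,\ w\notin T]\le P_\theta[w\in T,\ a\notin T]<\Gamma^{-6}.\qquad∎$$

**Lemma 13 (Progress lemma).** *Let $t\le R$. If $P_\theta[S\subseteq T]\ge\Gamma^{-5}$ for some $\theta\in\Theta_t$, then $|S|\le ht$. Moreover, every clique in $\mathcal K_t$ has at most $ht$ vertices.*

*Proof.* The second statement follows from the first, because Lemma 12 gives $P_\theta[J\subseteq T]\ge\gamma-L\Gamma^{-6}\ge\Gamma^{-5}$. We prove the first by induction. It is vacuous for $t=0$.

Suppose that it holds for $t$, but that $|S|>h(t+1)$ and $P_\theta[S\subseteq T]\ge\Gamma^{-5}$ for some $\theta\in\Theta_{t+1}$. Two independent certificates both contain $S$ with probability at least $\Gamma^{-10}>2\Gamma^{-11}$. We can therefore fix such a pair $T,T'$ that avoids the events in Lemma 11(c) and (d). Put
$$m=|T\cap T'|,\qquad J=T\cap T'\cap\mathcal K_t,\qquad u=m-|J|.$$
By induction $|J|\le ht$, so $u>h$. Let $v$ be any of the $u$ vertices of $(T\cap T')\setminus J$. It is $t$-light.

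We claim that $J$ lies in a shadow $I$ in $G-v$ with $|I|\le ht$. If $J=\emptyset$, take $I=\emptyset$. Otherwise, take $a$ and $\theta'\in\Theta_t$ from Lemma 12. The marginal of $v$ at $\theta'$ is at most $\gamma-\Gamma^{-4}$. Hence a certificate for $\theta'$ contains $a$ and avoids $v$ with probability at least $\Gamma^{-4}$.

Thus $(a,\theta')$ has a shadow $I$ in $G-v$. It contains $J$, since $\Gamma^{-6}/\Gamma^{-4}\le1/(2L)$. By (9), a certificate for $\theta'$ in $G$ contains $I$ with probability at least $\Gamma^{-4}/2\ge\Gamma^{-5}$. The induction hypothesis gives $|I|\le ht$, which proves the claim.

Since $|I|\le m-1$, Lemma 11(b) gives
$$z_\theta(v)<p^{2(m-u)-|I|-1}\le p^{m-2u}.$$
The event in (c) does not occur, so also $z_\theta(v)>p^m$. These bounds hold for all $u$ choices of $v$. Hence the event in (d) occurs for $T$, which is a contradiction. ∎

*Proof of Theorem 2.* Suppose that Lemma 11 holds and that the output lies in $\mathcal X_G$, as witnessed by a clique $C$. Since $\tanh3>0.995$, every $v\in C$ satisfies
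$$z_{\theta^*}(v)\ge\frac{2^{-2B}}B\big(1.4975^{0.74}\cdot0.5^{0.26}\big)^b\ge\frac{2^{-2B+0.17b}}B\ge2^B\ge p^{-1}.$$
By Lemma 11(b) with $I=J=\emptyset$, no vertex of $C$ is $R$-light. So $C\subseteq\mathcal K_R$, and Lemma 13 gives $|C|\le hR<L/4$, a contradiction.

Every deterministic algorithm with $R<L/(4h)$ rounds therefore outputs a point of $\mathcal X_G$ with probability $o(1)$. For a randomized algorithm, averaging and Lemma 9 give a graph and an oracle on which it fails. Finally, $L/(4h)=\Theta(\sqrt n/\log^{3/2}Q)$. ∎

## 5 Discussion and Applications

The upper bound that Theorem 2 matches is the following.

**Proposition 14 ([ABC+25]).** *Let $\mu$ be supported within distance $D$ of its mean, and let $\delta,\varepsilon>0$. With polynomially many score queries, one can sample within total variation distance $\varepsilon$ of $\mu*N(0,\delta I)$ in an expected $\sqrt n\cdot\operatorname{polylog}(n,D,1/\delta,1/\varepsilon)$ rounds.*

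As noted in [ABC+25], the sampler also tolerates small oracle errors. Our instances have $D\le2\sqrt n$ and $\delta=1/16$. Since failure means distance $1-o(1)$, truncating long runs extends both of our theorems to expected numbers of rounds and queries, for any constant total variation error below $1$.

Theorem 1 applies to any oracle that can be simulated by one round of weighted counting.

**Corollary 15.** *With polynomially many queries, sampling requires $\Omega(n^{1/3}/\log^{4/3}n)$ rounds even if all of the following are available exactly:*

1. *values of the generating polynomial $\sum_x\mu(x)\prod_{i:x_i=1}z_i$ at complex points;*
2. *derivatives of the score of any fixed order;*
3. *posterior marginals of $x$ given the output of any channel that corrupts the coordinates independently, as in masked and uniform discrete diffusion.*

*Proof.* For the first item, the restriction of the polynomial to the line $\operatorname{Re}z+s\operatorname{Im}z$ has degree at most $n$ in $s$. So $n+1$ real evaluations determine its value at $s=\sqrt{-1}$. The derivatives in the second item are determined by polynomially many tilted moments, each a ratio of weighted counts. For the third item, the likelihood of an observation is a product function. ∎

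In particular, an RNC sampler for planar perfect matchings, a problem listed as open in [ABC+25], cannot come from a reduction to weighted counting that works for all distributions.

The continuous multipliers in Section 3 are needed in this model. If all probabilities had a known common denominator, one evaluation at sufficiently fast-growing weights would encode the whole distribution in its digits.

## 6 Conclusion

We showed that exact scores and exact weighted counts do not allow general sampling in polylogarithmically many rounds. For scores with inverse-polynomial error, our lower bound shows that the $\widetilde O(\sqrt n)$ rounds of autospeculation are optimal up to logarithmic factors. Both results come from ensembles of subsamples taken at successive halving rates.

We have not determined the exponent for exact oracles, which lies between $1/3$ and $1/2$. Determining it would show whether exact scores give any polynomial saving in rounds over accurate ones.

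## Appendix: Standard Tools

**Lemma 16 (Auerbach's lemma).** *Every finite-dimensional normed space has a basis of unit vectors $f_i$ such that each $f=\sum_ia_if_i$ satisfies $|a_i|\le\|f\|$ for all $i$.*

**Lemma 17 (Azuma–Hoeffding for random subsets).** *Let $A$ be a uniform $b$-subset of a finite set. If exchanging one element changes $f(A)$ by at most $C$, then for every real $u$,*
$$\mathbb E\,e^{u(f(A)-\mathbb Ef)}\le e^{u^2C^2b/2}.$$

This is the Azuma–Hoeffding bound for the martingale that reveals the elements of $A$ one at a time. Its increments are at most $C$ in absolute value, by the usual exchange coupling.
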